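# The functions that act on fractional Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the functions $f$ for which $g\mapsto f\circ g$ preserves the Triebel–Lizorkin space $F^s_{p,q}(\mathbb R^n)$, or its intersection with $L^\infty$, for $s>1$, $1\le p<\infty$, $1\le q\le\infty$ and $(s,p)\ne(2,1)$. The condition is that $f'$ be a pointwise multiplier of $F^{s-1}_{p,q}(\mathbb R)$. This settles the range $1<s\le1+1/p$ for Bessel potential and Slobodeckij spaces, and proves the composition conjecture for $s>1+1/p$ in every dimension. For Besov spaces we show that the same conjecture is true when $sp>n$ or $q\le p$. It is false when $sp<n$ and $q>p$, and we find the correct condition there.

## 1. Introduction

All functions are real-valued. A Borel function $f:\mathbb R\to\mathbb R$ *acts* on a space $E$ if $f\circ g\in E$ for every $g\in E$. Throughout, $1\le p<\infty$ and $1\le q\le\infty$, so $f(0)=0$ is necessary. Recall that $F^s_{p,2}=H^s_p$ for $p>1$, and $F^s_{p,p}=B^s_{p,p}=W^{s,p}$ for non-integer $s$.

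### Previous results

See [RS, Ch. 5], [BS] and [B3] for surveys.

* For $0<s<1$ (Igari, Bourdaud–Kateb, Bourdaud [B2]) and for $W^{1,p}$ (Marcus–Mizel), the condition is local or global Lipschitz continuity. Bourdaud [B1] solved the problem for $W^{m,p}$ with integer $m\ge2$.
* For $1+1/p<s<n/p$, only linear functions act (Dahlberg, Bourdaud, Runst). One therefore also studies $E\cap L^\infty$.
* For $s>1+1/p$ and $E\in\{B,F\}$, the *composition conjecture* (see [BS]) says that $f$ acts on $E^s_{p,q}(\mathbb R^n)\cap L^\infty$ if and only if $f(0)=0$ and $f\in E^s_{p,q}(\mathbb R)$ locally. For $p>1$, Bourdaud, Moussai and Sickel proved this when $n=1$, and for Slobodeckij spaces in all dimensions [BMS1, BMS2]. Necessary conditions at $s=n/p$ are in [AB].
* For $1<s<1+1/p$, the function $|y|$ acts [BM]. More generally, so do Lipschitz functions with $f(0)=0$ and $\int\sup_{|h|\le t}|f'(y+h)-f'(y)|^p\,dy=O(t)$ [BK, Mo]. For necessary conditions see [B2, BMS3]. To my knowledge, no characterization was known for $1<s\le 1+1/p$ on the fractional scale, even for $H^s(\mathbb R)$.

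### New results

Let $M$ be the space of measurable $u$ such that $w\mapsto uw$ maps $F^{s-1}_{p,q}(\mathbb R)$ into itself, with the operator norm. Each condition on $f'$ below includes the requirement that $f$ be locally Lipschitz.

**Theorem 1.** Let $n\ge1$, $s>1$, $(s,p)\neq(2,1)$, $F=F^s_{p,q}(\mathbb R^n)$ and $f(0)=0$.

(a) $f$ acts on $F\cap L^\infty$ if and only if $\chi f'\in M$ for all $\chi\in C_c^\infty(\mathbb R)$.

(b) If $sp=n$ and $p>1$, then $f$ acts on $F$ if and only if $f'\in M$.

(c) If $sp<n$, then $f$ acts on $F$ if and only if $\sup_{R>0}\|f'(R\,\cdot)\|_M<\infty$.

In the remaining cases $F\subset L^\infty$, so (a) applies to $F$ itself. Moreover,
$$\|f\circ g\|_F\le C\|f'\|_M\big(\|g\|_F+\|\nabla g\|_{sp}^s\big).\tag{1}$$

For $s>1+1/p$, the space $F^{s-1}_{p,q}(\mathbb R)$ is an algebra, so (a) is exactly the composition conjecture. For $H^s$ with $1<s\le3/2$, the description of multipliers in [MS] makes the answer explicit: $u\in M$ if and only if $u\in L^\infty$ and
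$$\int_K\int_{\mathbb R}\frac{|u(y)-u(z)|^2}{|y-z|^{2s-1}}\,dz\,dy\le C\operatorname{cap}(K;H^{s-1})\quad\text{for all compact }K\subset\mathbb R.$$

**Theorem 2.** Let $s>1+1/p$ and $f(0)=0$.

(a) Suppose that $q\le p$, or $sp>n$, or $sp=n$ and $q<n-1$. Then $f$ acts on $B^s_{p,q}(\mathbb R^n)\cap L^\infty$ if and only if $f\in B^s_{p,q}(\mathbb R)$ locally.

(b) Suppose that $sp<n$ and $q>p$. Then $f$ acts on $B^s_{p,q}(\mathbb R^n)\cap L^\infty$ if and only if $f\in B^s_{p,p}(\mathbb R)$ locally.

Part (b) disproves the conjecture for Besov spaces. For $q=\infty$, the function $\max(y,0)^{s-1/p}$ is a counterexample.

We do not treat $F^2_{1,q}$. For Besov spaces with $p\ne q$, we do not treat $s\le1+1/p$, nor $sp=n$ with $q\ge n-1$.

### Method

Our argument resembles the scheme of Yang, Zhuo and Yuan [YZY], which builds on Frazier and Jawerth [FJ]. They measure smoothness on each dyadic cube against a set function, pass to coefficient sequences by atoms, and prove a trace theorem by moving coefficients from one dyadic grid to another.

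Here the analogue of the set function is the mean slope of $g$. On intervals where the oscillation of $g'$ is small against this slope, $g$ itself moves coefficients from the grid of its domain to the grid of its range. The result is a nonlinear trace theorem (Theorem 4), from which (1) follows. Variable exponents are not needed.

The integer-order model for Theorem 4 is Bourdaud's integration by parts [B1]. The form of (1) goes back to Adams and Frazier [AF].

## 2. Tools

Put $\sigma=s-1$ and $X=F^\sigma_{p,q}(\mathbb R)$. Let $\mathcal D_j$ be the set of half-open dyadic intervals of length $2^{-j}$, and let $3I$ be the closed concentric triple of $I$. Write $[x\pm t]=[x-t,x+t]$, and let $\mathcal M$ be the uncentred maximal operator. We use Borel representatives and the convention $0\cdot\infty=0$.

For functions on $\mathbb R$ define
$$E_m(g,I)=\inf_{\deg P<m}\sup_I|g-P|,\qquad S_mg(x)=\big\|t^{-s}E_m(g,[x\pm t])\big\|_{L^q((0,1),dt/t)},$$
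$$\omega_w(x,t)=\int_{x-t}^{x+t}|w(z)-w(x)|\,dz,\qquad Dw(x)=\big\|t^{-s}\omega_w(x,t)\big\|_{L^q((0,\infty),dt/t)}.$$
Monotonicity in $t$ gives
$$\omega_w(x,t)\lesssim t^sDw(x).\tag{2}$$
The identity $(uw)(z)-(uw)(x)=u(z)(w(z)-w(x))+w(x)(u(z)-u(x))$ gives
$$D(uw)\le|w|Du+\|u\|_\infty Dw,\qquad |w|Du\le D(uw)+\|u\|_\infty Dw.\tag{3}$$
For a nonnegative sequence $a=(a_J)$ indexed by dyadic intervals with $|J|\le1$, put
$$\Pi a=\sum_Ja_J|J|^\sigma1_{3J},\qquad\|a\|=\Big\|\sup_Ja_J1_J\Big\|_p.$$

We use the following known facts.

**(F1) Oscillations** [Tr2, 3.5.1, 3.5.3]. If $1<s<m$ and $g$ is continuous, then $\|g\|_{F^s_{p,q}(\mathbb R)}\sim\|g\|_p+\|S_mg\|_p$. If $0<\sigma<1$, then $\|w\|_X\sim\|w\|_p+\|Dw\|_p$.

**(F2) Fubini property** [Tr3, Thm. 4.4]. $\|g\|_F^p$ is equivalent to the sum, over the coordinate directions, of the integrals of $\|g|_\ell\|^p_{F^s_{p,q}(\mathbb R)}$ over the lines $\ell$ in that direction.

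In (F1) and (F2), finiteness of the second expression implies membership in the space.

**(F3) Gagliardo–Nirenberg inequality** (Oru; see [BrM]). Let $\tau>0$, $0<\vartheta<1$, $1<r\le\infty$ and $1/p_1=\vartheta/p+(1-\vartheta)/r$. For every $q_1$,
$$\|w\|_{F^{\vartheta\tau}_{p_1,q_1}}\lesssim\|w\|_{F^\tau_{p,q}}^\vartheta\|w\|_r^{1-\vartheta}.$$
In particular, $\|\nabla g\|^s_{sp}\lesssim\|g\|_\infty^{s-1}\|g\|_F$.

**(F4) Atoms** [FJ]. Every $w\in X$ satisfies $|w|\le\Pi a$ a.e. for some $a$ with $\|a\|\lesssim\|w\|_X$. For $\rho\in C_c^\infty(\mathbb R^n)$,
$$\Big\|\sum_{k\ge0}t_k\rho(2^k\cdot)\Big\|_F\lesssim\Big\|\sum_{k\ge0}|t_k|2^{ks}1_{[0,2^{-k})^n}\Big\|_p.$$

**(F5) Lifting, scaling, localization** [Tr1; Tr2, 2.4.7]. On $\mathbb R$ we have $\|g\|_F\sim\|g\|_p+\|g'\|_X$. The homogeneous seminorm $[g]$ satisfies
$$\|g\|_F\sim\|g\|_p+[g],\qquad [g(\lambda\cdot)]\sim\lambda^{s-n/p}[g],$$
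and likewise for $X$. If $\chi\in C_c^\infty$ and $\sum_k\chi(\cdot-k)=1$, then $\|w\|_X^p\sim\sum_k\|\chi(\cdot-k)w\|_X^p$. Hence $\|u\|_M\sim\sup_k\|\chi(\cdot-k)u\|_M$.

**(F6) Necessary conditions** [B2; RS, 5.3.1; B3, §4]. A function acting on $F\cap L^\infty$ or on $B^s_{p,q}\cap L^\infty$ is locally Lipschitz. If $f$ acts on $F\not\subset L^\infty$, then $f$ is Lipschitz. In that case there are also $c_1,c_2>0$ and a ball $B_0$ centred at $0$ such that $\|f\circ g\|_F\le c_2$ whenever $\|g\|_F\le c_1$ and $\operatorname{supp}g\subset B_0$.

We also use the standard Sobolev embeddings, algebra properties and Fatou property [RS]. Considering powers of $u$ shows that $\|u\|_\infty\le\|u\|_M$.

The first step of the next proof is a form of the known independence of capacities from $q$; compare [AH, Ch. 4].

**Lemma 3.** Let $0<\sigma<1$ and $\|a\|\le1$.

(i) There is $w\in X$ with $w\ge\Pi a$ and $\|w\|_X\le C$.

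(ii) There is $v:\mathbb R\to[1,\infty]$ with $v\ge\Pi a$ on $[-1,1]$ and
$$\mathcal Mv\le C_0v,\qquad\|Dv\|_p\le C,\qquad\int_{-5}^5v\le C,\qquad v\le C\text{ outside }[-5,5].$$

*Proof.* Let $\mathcal R_k$ be the family of maximal $J$ with $a_J>2^k$, and put $b_R=\sum_{k:\,R\in\mathcal R_k}2^k$. Then $\sum_Rb_R1_R\le2\sup_Ja_J1_J$. Each $J$ with $2^k<a_J\le2^{k+1}$ lies in some $R\in\mathcal R_k$, and $\sum_{J\subset R}|J|^\sigma1_{3J}\lesssim|R|^\sigma1_{3R}$. Hence $\Pi a\lesssim\Pi b$.

Write $\eta_R(y)=\eta((y-y_R)/|R|)$, where $y_R$ is the centre of $R$. If $0\le\psi(y)\lesssim(1+|y|)^{-1-\varepsilon}$, then $\int\psi_R|\phi|\lesssim\int_R\mathcal M\phi$. By duality and the maximal theorem on $L^{p'}$, $\|\sum b_R\psi_R\|_p\lesssim1$.

Put $w_\eta=\sum b_R|R|^\sigma\eta_R$, so that $Dw_\eta\le\sum b_R(D\eta)_R$.

For (i), take $\eta\in C_c^\infty$ with $\eta\ge1_{[-2,2]}$. Then $\eta+D\eta\lesssim(1+|y|)^{-1-\sigma}$, and $w=Cw_\eta$ works.

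For (ii), first discard the $J$ for which $3J$ misses $[-1,1]$. All remaining intervals lie in $[-3,3]$. Take $\eta=(1+|y|)^{-\kappa}$ with $1-\sigma<\kappa<1$. Then
$$\mathcal M\eta\lesssim\eta,\qquad\omega_\eta(y,t)\lesssim t\,\eta(y)\min\{1,t/(1+|y|)\},$$
so $D\eta\lesssim(1+|y|)^{-\kappa-\sigma}$. Thus $v=1+Cw_\eta$ majorizes $\Pi a$ and satisfies the first two bounds. The other two follow from $|R|^\sigma\eta_R(y)\le|R|\,|y-y_R|^{-\kappa}$ and $\sum b_R|R|\lesssim1$. ∎

## 3. A nonlinear trace theorem

**Theorem 4.** Let $1<s<2$. Let $g$ be locally absolutely continuous on $\mathbb R$, with $H=\|Dg'\|_p+\|g'\|_{sp}^s<\infty$. There is a sequence $a$ with
$$\|a\|^p\le\sum_J|J|a_J^p\le CH^p$$
such that, for every Borel $W:\mathbb R\to[0,\infty]$,
$$\int|g'(x)|^{sp}\,W(g(x))\,dx\le\int(\Pi a)(y)^p\,W(y)\,dy.\tag{4}$$

*Proof.* Assume $g$ is not constant. For a dyadic interval $I$ of any length, with parent $\hat I$, put
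$$\lambda_I=\frac1{|I|}\int_Ig',\qquad\beta_I=\frac1{|I|}\int_{3I}|g'-\lambda_I|,\qquad\ell_I=|\lambda_I||I|.$$
Then
$$|\lambda_I-\lambda_{\hat I}|\le2\beta_{\hat I},\qquad|g(z)-g(x)-\lambda_I(z-x)|\le|I|\beta_I\quad(x,z\in3I).\tag{5}$$
Let $h_I$ be the least number of the form $2^k$, $k\in\mathbb Z$, that is at least
$$\sup_{I'\supset I}\big(|I'|^{-\sigma}\beta_{I'}+|\lambda_{I'}|^s\big).$$
Then $h_I\ge h_{\hat I}>0$. By (2), $h_I\lesssim h(x)$ for $x\in I$, where $h=Dg'+(\mathcal Mg')^s$. Since $sp>1$, we have $\|h\|_p\lesssim H$.

Set $K=4/(1-2^{-\sigma})>8$. Call $I$ *flat* if $|\lambda_I|\ge K|I|^\sigma h_I$. If $I$ is flat and $I'$ is a child of $I$, then
$$\beta_I\le|\lambda_I|/K,\qquad0<\ell_I\le1/8,\qquad\ell_{I'}\le\tfrac58\ell_I.\tag{6}$$
The middle bound uses $h_I\ge|\lambda_I|^s$. Also $|\lambda_{I'}|\ge(1-2/K)|\lambda_I|\ge2^{-\sigma}|\lambda_I|$. Therefore
$$I\text{ flat and }h_{I'}=h_I\quad\Longrightarrow\quad I'\text{ flat}.\tag{7}$$

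*Step 1: packing.* A *top* is a flat interval whose parent is not flat. Let $\mathcal S$ consist of the tops and of the flat $I$ with $h_I>h_{\hat I}$.

Suppose $I\subsetneq I'$, with $I'\in\mathcal S$ and $h_I=h_{I'}$. Then $h_I=h_{\hat I}$, and $\hat I$ is flat by (7). So $I\notin\mathcal S$. Thus members of $\mathcal S$ with equal $h_I$ are disjoint. Summing a geometric series gives $\sum_{\mathcal S}h_I^p1_I\lesssim h^p$, and hence
$$\sum_{I\in\mathcal S}|I|h_I^p\lesssim H^p.\tag{8}$$

*Step 2: chains.* Let $\Omega=\{x:g'(x)\ne0,\ h(x)<\infty\}$ and $x\in\Omega$. As $I$ shrinks to $x$, $\lambda_I\to g'(x)$ by (2), while $h_I$ stays bounded. So all small $I\ni x$ are flat.

By (6), there is a largest $T(x)\ni x$ such that every $I$ with $x\in I\subset T(x)$ is flat. It is a top. The chain
$$\mathcal C(x)=\{I\in\mathcal S:x\in I\subset T(x)\}=\{I_0\supsetneq\dots\supsetneq I_N\},\qquad I_0=T(x),$$
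is finite, because $h_I$ at least doubles at each step.

Put $\gamma=s-1/p>0$ and
$$c_I=|\lambda_I|^{\gamma-1}|I|^\sigma h_I=\ell_I^{\sigma-1/p}|I|^{1/p}h_I.$$
We claim that
$$|g'(x)|^\gamma\lesssim\sum_{I\in\mathcal C(x)}c_I.\tag{9}$$
Let $\mu_k=|\lambda_{I_k}|$ and $\mu_{N+1}=|g'(x)|$. Along the intervals containing $x$, $h_I$ equals $h_{I_k}$ from $I_k$ until just before $I_{k+1}$, and forever if $k=N$. So (5) gives
$$|\mu_{k+1}-\mu_k|\le2\sum_{j\ge0}2^{-j\sigma}|I_k|^\sigma h_{I_k}=\tfrac K2|I_k|^\sigma h_{I_k}\le\mu_k/2.$$
By the mean value theorem, $\mu_{k+1}^\gamma-\mu_k^\gamma\lesssim c_{I_k}$. Since $\hat I_0$ is not flat, (5) also gives $\mu_0\le2^\sigma(K+2)|I_0|^\sigma h_{I_0}$, so $\mu_0^\gamma\lesssim c_{I_0}$. Summing proves (9).

*Step 3: distinct points of a level set have disjoint chains.* Suppose $x\ne z$ in $\Omega$ and their chains share an interval. Both $T(x)$ and $T(z)$ are the smallest top containing that interval, so they coincide.

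Choose $I$ with $x\in I\subset T(x)$ and $|I|/2<|x-z|\le|I|$. This interval is flat, so (5) and (6) give $|g(z)-g(x)|\ge(1/2-1/K)\ell_I>0$.

*Step 4: transfer to the range.* For $I\in\mathcal S$, choose a dyadic $J(I)$ meeting $g(I)$ with $2\ell_I\le|J(I)|<4\ell_I$. By (5) and (6), $|J(I)|\le1$ and $g(I)\subset3J(I)$. Define $a$ by
$$|J|a_J^p=\sum_{I\in\mathcal S:\ J(I)=J}|I|h_I^p.$$
The required bound on $a$ is (8).

By (6), at most two members of a chain have the same value of $|J(I)|$. Fix $y$, and split the sum in (9) according to this value. Minkowski's inequality and Step 3 give
$$\Big(\sum_{x\in\Omega,\ g(x)=y}|g'(x)|^{sp-1}\Big)^{1/p}\lesssim\sum_{l\ge0}\Big(\sum_{\substack{I\in\mathcal S,\ J(I)\in\mathcal D_l\\ y\in3J(I)}}c_I^p\Big)^{1/p}\lesssim\Pi a(y).$$
After multiplying $a$ by a constant, (4) follows from the area formula. ∎

## 4. Sufficiency in Theorem 1

For large $s$, the following lemma replaces the higher-order chain rule.

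**Lemma 5.** Let $f$ be $L$-Lipschitz and let $g$ be continuous on a compact interval $I$. Then
$$E_{m^2}(f\circ g,I)\le E_m(f,g(I))+C_mL\,E_m(g,I).$$

*Proof.* We may assume that $J=g(I)$ is not a point. Let $P$ and $Q$ be best approximations of degree less than $m$ to $g$ on $I$ and to $f$ on $J$. Since $|g-P|\le|J|/2$ on $I$, we have $P(I)\subset3J$.

On $J$, the polynomial $Q$ differs from a constant by at most $L|J|$. Equivalence of norms on polynomials gives $|Q'|\le C_mL$ on $3J$. Now $\deg(Q\circ P)<m^2$, and
$$|f\circ g-Q\circ P|\le|(f-Q)\circ g|+|Q\circ g-Q\circ P|.\qquad∎$$

Whenever $s>1+1/p$, we choose
$$\max(1,s/2)<\alpha<s-1/p,\qquad s_1=s/\alpha,\qquad p_1=\alpha p.\tag{10}$$
Then $s_1p_1=sp$ and $1+1/p_1<s_1<2$.

**Proof of (1).** By (F2), it suffices to treat $n=1$. Put $u=f'$ and normalize $\|u\|_M=1$. Then $f$ is 1-Lipschitz and $\|f\circ g\|_p\le\|g\|_p$. Let $\Lambda=\|g\|_F+\|g'\|_{sp}^s$.

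*Case $1<s<2$.* Write $y=g(x)$. Compare $f(g(z))$ first with $f(y+g'(x)(z-x))$, and then with $f(y)+u(y)g'(x)(z-x)$. This gives
$$E_2(f\circ g,[x\pm t])\le\omega_{g'}(x,t)+\omega_u(y,|g'(x)|t).$$
Hence
$$S_2(f\circ g)\le Dg'+|g'|^s\,(Du)\circ g.$$
By Theorem 4 and Lemma 3(i), the last term has $L^p$ norm at most $\|wDu\|_p$ for some $w$ with $\|w\|_X\lesssim\Lambda$. By (3), $\|wDu\|_p\lesssim\|uw\|_X+\|w\|_X\lesssim\Lambda$. Now apply (F1).

*Case $s\ge2$.* Here $s>1+1/p$, so (10) is available. Fix $m>s$ and put
$$U(y)=\big\|\tau^{-s}E_m(f,[y\pm\tau])\big\|_{L^q((0,\infty),d\tau/\tau)}\le S_mf(y)+C.$$
On $[k-1,k+2]$, $f$ agrees up to a constant with a function of $F$-norm $O(1)$. To see this, multiply $u$ by a cutoff, subtract a bump supported elsewhere to make the integral zero, and integrate. So (F1) gives
$$\sup_k\int_k^{k+1}U^p\lesssim1.\tag{11}$$

For $z\in[y\pm\tau]$ we have $E_m(f,[y\pm\tau])\lesssim\tau^sU(z)$. Averaging in $z$ gives the bound $C\tau^{s-1/p}$ for $\tau\le1$. For $\tau>1$ the Lipschitz condition gives the bound $\tau$. Thus $E_m(f,[y\pm\tau])\lesssim\tau^\alpha$ for all $\tau>0$.

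On $[x\pm t]$ we have $|g-g(x)|\le2\max\{|g'(x)|t,\ \omega_{g'}(x,t)\}$. Lemma 5 therefore yields
$$S_{m^2}(f\circ g)\lesssim S_mg+|g'|^s\,U\circ g+(D_1g')^\alpha,\tag{12}$$
where $D_1$ is $D$ with $(s,q)$ replaced by $(s_1,\alpha q)$. By (F1) and (F3) with $\vartheta=(s_1-1)/(s-1)$,
$$\|(D_1g')^\alpha\|_p=\|D_1g'\|_{p_1}^\alpha\lesssim\|g'\|_X^{\alpha\vartheta}\big(\|g'\|_{sp}^s\big)^{1-\alpha\vartheta}\lesssim\Lambda.$$

Apply Theorem 4 with parameters $(s_1,p_1,\alpha q)$, and write $\Pi_1$ for the corresponding operator. It gives $a$ with $\sum|J|a_J^{p_1}\lesssim\Lambda^p$. Since $s_1-1>1/p_1$, summing over scales gives
$$\sup_{[k,k+1]}(\Pi_1a)^{p_1}\lesssim\sum_{J\subset[k-2,k+3]}|J|a_J^{p_1}.$$
With (4) and (11), this shows that $\int|g'|^{sp}U(g)^p\lesssim\Lambda^p$. So every term on the right of (12) has $L^p$ norm $O(\Lambda)$. This proves (1). ∎

**The three sufficiency statements.** For (a), replace $f$ by $\int_0^y\chi f'$, where $\chi=1$ on $[-\|g\|_\infty,\|g\|_\infty]$, and use (1) and (F3).

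For (b), use (1) and the embedding $F\subset W^{1,sp}$.

For (c), put $f_R=f(R\,\cdot)/R$, so that $f\circ g=R\,f_R\circ(g/R)$. In dimension one, (1) gives
$$\|f\circ g\|_{F^s_{p,q}(\mathbb R)}\lesssim\|g\|_{F^s_{p,q}(\mathbb R)}+R^{1-s}\|g'\|_{sp}^s.$$
The last norm is finite by (F3), since $F^s_{p,q}(\mathbb R)\subset L^\infty$. Let $R\to\infty$, then apply (F2). ∎

## 5. Necessity in Theorem 1

**Proposition 6.** There is a family $\mathcal G$, bounded in $F\cap L^\infty$ and supported in a fixed cube, with the following property. Suppose $f$ is $L$-Lipschitz, $f(0)=0$, and $f\circ G\in F$ for all $G\in\mathcal G$. Then for every $\chi\in C_c^\infty(-1,1)$ we have $\chi f'\in M$, and
$$\|\chi f'\|_M\le C_\chi\Big(L+\sup_{G\in\mathcal G}[f\circ G]\Big).$$

*Proof.* Fix $\zeta\in C_c^\infty(-5,5)$ with $\zeta=1$ on $[-1,1]$. We take $G(x)=g_0(x_1)\zeta(x_2)\cdots\zeta(x_n)$, where the $g_0$ are supported in $[-5,5]$ and form a bounded subset of $F^s_{p,q}(\mathbb R)$. By (F2), $\mathcal G$ is bounded and
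$$\|f\circ g_0\|_{F^s_{p,q}(\mathbb R)}\lesssim\|f\circ G\|_F\lesssim L+[f\circ G].$$
If $s\ge2$, the single function $g_0(x)=x\zeta(x)$ suffices, because $X$ is an algebra. So let $1<s<2$, and put $u=f'$.

*Step 1: a reverse chain rule.* Let $g$ be locally absolutely continuous and put $\Phi=(u\circ g)g'$, so that $\Phi=(f\circ g)'$ a.e. With $y=g(x)$ and $\lambda=|g'(x)|>0$, we claim that
$$\omega_u(y,\lambda t/2)\le\omega_\Phi(x,t)+4L\,\omega_{g'}(x,t).$$
The left side is at most $2L\lambda t$, so the claim holds if $\omega_{g'}(x,t)\ge\lambda t/2$. Otherwise $g([x\pm t])\supset[y\pm\lambda t/2]$, and the left side is at most
$$\int_{x-t}^{x+t}|u(g(z))-u(y)|\,|g'(z)|\,dz\le\omega_\Phi(x,t)+L\,\omega_{g'}(x,t).$$
This proves the claim. Taking norms in $t$ gives
$$|g'|^s\,(Du)\circ g\lesssim D\Phi+L\,Dg'.\tag{13}$$

*Step 2: a test function with prescribed slopes.* Let $w\in X$ have norm at most a small fixed constant. By (F4) and Lemma 3(ii), there is $v$ as in that lemma with $v\ge|w|$ a.e. on $[-1,1]$.

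Put $\theta=p/(sp-1)$, and let $g$ be the inverse of $\Gamma(y)=\int_0^yv^{-\theta}$. Since $\Gamma'>0$ a.e., $g$ is locally absolutely continuous, with $g'=v^\theta\circ g$.

Fix $x$ with $v(y)<\infty$, where $y=g(x)$. Jensen's inequality and $\mathcal Mv\le C_0v$ give $|\Gamma(z)-\Gamma(y)|\ge|z-y|(C_0v(y))^{-\theta}$. Hence
$$g([x\pm t])\subset[y\pm\tau],\qquad\tau=(C_0v(y))^\theta t.$$
We claim that
$$\omega_{g'}(x,t)\lesssim\omega_v(y,\tau)/v(y).\tag{14}$$
The left side is at most $4\tau$, so (14) holds if $\omega_v(y,\tau)\ge\tau v(y)$.

Otherwise the mean of $v$ on $[y\pm\tau]$ is at least $v(y)/2$. Then $v\ge v(y)/(2C_0)$ throughout that interval. Since $r\mapsto r^{-\theta}$ is Lipschitz on $[1/(2C_0),\infty)$,
$$\omega_{g'}(x,t)=\int_{g([x\pm t])}\Big|1-\Big(\frac{v(z)}{v(y)}\Big)^{-\theta}\Big|\,dz\lesssim\frac{\omega_v(y,\tau)}{v(y)}.$$
This proves (14).

Consequently $Dg'(x)\lesssim v(y)^{\theta s-1}Dv(y)$. As $dx=v^{-\theta}dy$ and $\theta(sp-1)=p$, we obtain
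$$\|Dg'\|_p\lesssim\|Dv\|_p\lesssim1.$$
Because $v\ge1$ everywhere and $v\le C$ outside $[-5,5]$, we have $|g|\lesssim1$ on $[-5,5]$ and $g'\lesssim1$ outside it. So $\int_{-5}^5g'\lesssim1$, and (2) gives $g'\lesssim1+Dg'$ on $[-5,5]$.

Since $D\zeta\lesssim(1+|x|)^{-s}$, (3) shows that $\|\zeta g'\|_X\lesssim1$. Also $\zeta'g$ is bounded in $W^{1,p}\subset X$. Thus $g_0=\zeta g$ is bounded in $F^s_{p,q}(\mathbb R)$, uniformly in $w$. These functions define $\mathcal G$.

*Step 3: conclusion.* We have $g_0=g$ on $g^{-1}([-1,1])\subset[-1,1]$. A change of variables and (13) give
$$\int_{-1}^1|w|^p(Du)^p\le\int_{-1}^1v^p(Du)^p\le\int|g_0'|^{sp}\,(Du)(g_0)^p\lesssim\big(L+[f\circ G]\big)^p.$$
By (3) and (F1), $\|\chi uw\|_X\lesssim L+[f\circ G]<\infty$. Both assertions follow. ∎

**Necessity in (a).** By (F6), $f$ is locally Lipschitz. Each $f_R$ also acts, and it agrees with a Lipschitz function on an interval containing $[-1,1]$ and the ranges of all $G\in\mathcal G$. So $\chi f'(R\,\cdot)\in M$ for all $R>0$ and all $\chi\in C_c^\infty(-1,1)$. Dilations preserve $M$, which gives the claim.

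**Necessity in (b).** Take $B_0,c_1,c_2$ from (F6), and $\rho\in C_c^\infty(B_0)$ equal to 1 near $0$. The function $\rho_N=N^{-1}\sum_{k=1}^N\rho(2^k\cdot)$ equals 1 near $0$, and $\|\rho_N\|_F\lesssim N^{1/p-1}$ by (F4).

By (F5), fix $\delta>0$ such that $\|\delta G(\lambda\cdot)\|_F\le c_1/2$ for all $\lambda\ge1$ and $G\in\mathcal G$. Given $b\in\mathbb R$, choose $N$ with $\|b\rho_N\|_F\le c_1/2$. Then choose $\lambda$ so large that $\rho_N=1$ on the supports of all $G(\lambda\cdot)$. With $f^b(y)=f(b+\delta y)-f(b)$,
$$(f^b\circ G)(\lambda\cdot)=f\circ\big(b\rho_N+\delta G(\lambda\cdot)\big)-f\circ(b\rho_N).$$
Hence $[f^b\circ G]\lesssim c_2$. Proposition 6 gives $\sup_b\|\chi f'(b+\delta\,\cdot)\|_M<\infty$. By localization (F5), $f'(\delta\,\cdot)\in M$, so $f'\in M$.

**Necessity in (c).** For large $R$, define $\lambda$ by $R\lambda^{s-n/p}=\delta$, where $\delta$ is small and fixed. Then (F6) applies to $RG(\lambda\cdot)$ and gives $[f_R\circ G]\lesssim c_2/\delta$. By Proposition 6, $\|\chi f'(R\,\cdot)\|_M\le C$ for all large $R$. We take $\chi=1$ near $0$.

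For $0<\varepsilon\le1$, (F5) gives
$$\|u(\varepsilon\cdot)w\|_X\lesssim\|u\|_\infty\|w\|_p+\varepsilon^{\sigma-1/p}\|u\,w(\cdot/\varepsilon)\|_X\lesssim\|u\|_M\|w\|_X.$$
Apply this to $u=\chi f'(R\,\cdot/\varepsilon)$. For every $R>0$ and all small $\varepsilon$, we get $\|\chi(\varepsilon\cdot)f'(R\,\cdot)\|_M\le C'$. Let $\varepsilon\to0$ and use the Fatou property. This completes the proof of Theorem 1. ∎

## 6. Besov spaces: proof of Theorem 2

Write $x=(x_1,x')$. For $g$ continuous on almost every line parallel to $e_1$, and $j\in\mathbb Z$, put
$$A_j^m(g)=2^{j(sp-1)}\int_{\mathbb R^{n-1}}\sum_{I\in\mathcal D_j}E_m(g(\cdot,x'),3I)^p\,dx'.$$
There is no integral when $n=1$. Let $r=q/p$.

**Lemma 7.** Let $1/p<s<m$. Then $\|A^m(g)\|_{\ell^r(\mathbb Z)}\lesssim\|g\|^p_{B^s_{p,q}}$. Conversely, if $g\in L^p$ and $(A_j^m(g))_{j\ge0}\in\ell^r$ for each coordinate direction, then $g\in B^s_{p,q}$.

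*Proof.* For $\phi\in C^1(\mathbb R)$,
$$\sum_{I\in\mathcal D_j}\sup_{3I}|\phi|^p\lesssim2^j\int|\phi|^p+\int|\phi|^{p-1}|\phi'|.$$
Let $g=\sum_{k\ge0}g_k$ be a Littlewood–Paley decomposition. Apply this inequality to $g_k$ when $k\ge j$. When $k<j$, use Taylor's formula and apply it to $\partial_1^mg_k$. Bernstein's inequality gives
$$A_j^m(g_k)^{1/p}\lesssim\min\big\{2^{(j-k)(s-1/p)},\,2^{(k-j)(m-s)}\big\}\,2^{ks}\|g_k\|_p.$$
The same argument shows that $\sum g_k$ converges uniformly on almost every line. Summing in $k$ proves the first assertion.

For the converse, $2^{jsp}\|\Delta^m_{te_1}g\|_p^p\lesssim A_j^m(g)$ when $|t|\le2^{-j}/m$. Now use the classical description of $B^s_{p,q}$ by differences in the coordinate directions [Tr1, §2.5]. ∎

### Sufficiency

After dilating and cutting off $f$, we may assume that $|g|\le1$ and that $f$ has compact support. In particular $f$ is Lipschitz. Fix $m>s$, take parameters as in (10), and put $\varepsilon_l=A_l^m(f)$. By Lemma 7, $\varepsilon\in\ell^r$ in case (a) and $\varepsilon\in\ell^1$ in case (b).

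Since $s>1+1/p$, $g$ is $C^1$ on almost every line parallel to $e_1$. On such a line, let $N(\lambda)$ be the number of components of $\{g'\neq0\}$ on which $|g'|$ somewhere exceeds $\lambda$. Splitting into intervals of monotonicity is also the starting point of [BK, BMS2].

*Step 1: multiplicity.* To each $I\in\mathcal D_j$ with $2^{-l-1}<|g(3I)|\le2^{-l}$, assign some $J\in\mathcal D_l$ with $g(3I)\subset3J$. Put $\lambda=2^{j-l-4}$. Then
$$\int_{3I}|g'|1_{\{|g'|>\lambda\}}\ge2^{-l-2},\qquad\int_{g^{-1}(3J)}|g'|1_{\{|g'|>\lambda\}}\le3\cdot2^{-l}N(\lambda).$$
The second bound holds because $g$ is injective on each component. The intervals $3I$ overlap three times, so each $J$ is assigned to at most $36N(\lambda)$ intervals. By Lemma 5,
$$A_j^{m^2}(f\circ g)\lesssim A_j^m(g)+\sum_l\varepsilon_l\,\nu_{j-l-4},\qquad\nu_k=2^{k(sp-1)}\int N(2^k)\,dx'.\tag{15}$$

*Step 2: estimate of $\nu$.* In each component counted by $N(2^k)$, choose $x$ with $|g'(x)|>2^k$. Let $z>x$ be the first point with $|g'(z)|=2^{k-1}$. Since $|g|\le1$, this point exists and $z-x\le2^{2-k}$.

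Choose $i$ with $2^{-i-1}<z-x\le2^{-i}$, and $I\in\mathcal D_i$ containing $x$. Then $i>k-3$ and $E_1(g',3I)\ge2^{k-2}$. The intervals $[x,z]$ are disjoint, so each $I$ arises at most twice. Therefore
$$N(2^k)\lesssim2^{-kp_1}\sum_{i>k-3}\sum_{I\in\mathcal D_i}E_1(g',3I)^{p_1}.$$

Let $b_i$ be $A_i^1(\partial_1g)$ formed with the parameters $(s_1-1,p_1)$, and put $\kappa=sp-p_1-1>0$. Integrating in $x'$ gives $\nu_k\lesssim\sum_{i>k-3}2^{(k-i)\kappa}b_i$. By Lemma 7,
$$g\in B^{s_1}_{p_1,\alpha q}\ \Longrightarrow\ \nu\in\ell^r,\qquad\qquad g\in B^{s_1}_{p_1,p_1}\ \Longrightarrow\ \nu\in\ell^1.$$

The first hypothesis always holds, because $\|g_k\|_{p_1}^\alpha\le\|g_k\|_p\|g_k\|_\infty^{\alpha-1}$. The second holds by Sobolev embedding if $sp>n$. It also holds if $sp=n$ and $q<n-1$, since (10) then allows $p_1\ge q$.

*Step 3: summation.* If $q\le p$, use $\ell^r*\ell^r\subset\ell^r$. In all other cases of the theorem $r>1$, and one of $\varepsilon,\nu$ lies in $\ell^1$ while the other lies in $\ell^r$. So the right side of (15) is in $\ell^r$. The same argument applies in every direction, and Lemma 7 gives $f\circ g\in B^s_{p,q}$.

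### Necessity

Let $f$ act. It is continuous by (F6). The space $B^s_{p,q}\cap L^\infty$ is an algebra, and smooth functions vanishing at $0$ act on it. Hence $\chi f$ acts for every $\chi\in C_c^\infty$, and we may assume $\operatorname{supp}f\subset[-R,R]$.

Put $\varepsilon_l=A_l^m(f)$ for $l\ge0$. Choose $\phi\in C_c^\infty(\mathbb R^n)$ with $\phi(x)=x_1$ on $[-R-3,R+3]^n$. Then $A_j^m(f\circ\phi)\ge\varepsilon_j$, so $f\in B^s_{p,q}(\mathbb R)$ by Lemma 7. This completes (a).

Now let $sp<n$ and $r>1$. Given a nonnegative $c\in\ell^r(\mathbb N_0)$, put
$$N_k=\lceil c_k2^{k(n-sp)}\rceil,\qquad d_k=N_k2^{k(sp-n)}.$$
Then $c_k\le d_k\le c_k+2^{-k(n-sp)}$, so $d\in\ell^r$.

Let $G_k$ be a sum of $N_k$ functions $\phi(2^kx-z)$ with $z\in\mathbb Z^n$. Choose all the supports, over all $k$, to be disjoint and locally finite. The function $g=\sum G_k$ is bounded and lies in $L^p$, and
$$\|\Delta^m_{te_i}G_k\|_p\lesssim\min\{1,(2^k|t|)^m\}\,2^{-ks}d_k^{1/p}.$$
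Hence $g\in B^s_{p,q}\cap L^\infty$.

For $k\le j$, rescaling shows that each bump of $G_k$ contributes at least $2^{k(sp-n)}\varepsilon_{j-k}$ to $A_j^m(f\circ g)$. Therefore
$$\sum_{k=0}^jc_k\,\varepsilon_{j-k}\le A_j^m(f\circ g).$$
The right side is in $\ell^r$. So convolution with $\varepsilon$ maps $\ell^r(\mathbb N_0)$ into itself, and it is bounded by the closed graph theorem. Testing on $c=1_{[0,2N]}$ gives $\sum_{l\le N}\varepsilon_l\le C$ for all $N$. By Lemma 7, $f\in B^s_{p,p}(\mathbb R)$. ∎
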